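\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\fD}{\mathfrak D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}

\title[Long-range exclusion without the gradient condition]{Long-range exclusion without the gradient condition: the hydrodynamic limit and its breakdown}
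\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study symmetric exclusion processes on $\Z^d$ with $\gamma$-stable jumps, whose rates are an arbitrary positive local function of the configuration around the two endpoints. No gradient condition is imposed. We identify the nonlinear nonlocal equation that governs the density, and we prove the hydrodynamic limit for every uniformly continuous initial profile that is a square-integrable perturbation of a constant. We then show that continuity cannot be dropped. For every $d\ge2$ and $\gamma\in(0,2)$ there are reversible rates, arbitrarily close to constant, and a profile with a single point of discontinuity, for which the law of large numbers fails along every subsequence. The macroscopic evolution remains random, and finitely many occupation variables suffice to decide it.
\end{abstract}

\maketitle

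\section{Introduction}

A hydrodynamic limit is a law of large numbers. It says that the initial density of a large particle system determines the later density, through a deterministic equation, whatever the microscopic details. Cardoso, Gon\c calves and Nahum \cite{CGN} ask which equations can be derived in this way. They construct exclusion processes with long jumps that lead to $\partial_t\rho=\Delta^{\gamma/2}F(\rho)$, with $F$ a power series, using rates designed for that purpose. Here we let the rates be arbitrary. We find the equation and prove the law of large numbers for continuous profiles. For discontinuous profiles we show that the law of large numbers can be false, even for a reversible, uniformly elliptic dynamics close to simple exclusion.

\subsection{Exclusion with long jumps and hydrodynamic limit}

Each site of $\Z^d$ holds at most one particle. The contents of $x$ and $y$ are exchanged at rate $|x-y|^{-d-\gamma}c_{\{x,y\}}(\eta)$, where $\gamma\in(0,2)$ and the positive factor $c_{\{x,y\}}$ depends on the configuration near $x$ and near $y$. Space is contracted by $n$ and time is accelerated by $n^\gamma$. The equation that emerges is
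\begin{equation}\label{eq}
\partial_t\rho_t(u)=\mathrm{p.v.}\int_{\R^d}D\big(\rho_t(u),\rho_t(v)\big)\,\frac{\rho_t(v)-\rho_t(u)}{|v-u|^{d+\gamma}}\,dv .
\end{equation}
Here $D(a,a')$ is the mean of the rate when the two endpoints see independent Bernoulli environments of densities $a$ and $a'$. The equation $\partial_t\rho=\Delta^{\gamma/2}F(\rho)$ corresponds to the special case in which $(a'-a)D(a,a')$ is a difference $F(a')-F(a)$. In general, \eqref{eq} has no comparison principle.

\subsection{Comparison with previous literature}

Jara \cite{Jara} treated simple exclusion and zero-range processes with long jumps. Porous medium nonlinearities were obtained in \cite{CdPG,CG} and power series in \cite{CGN}, always with rates that satisfy a form of the gradient condition. For nearest-neighbour jumps, Nahum \cite{Nahum} realizes every positive continuous diffusivity. He lists the fractional case as open, because the available long-jump construction destroys the gradient property. Sethuraman and Shahar \cite{SS} consider asymmetric long jumps with rates that depend only on the two endpoints. For $\gamma<1$ they show that limit points solve a nonlocal equation with a two-point flux, and they leave uniqueness open. Equations like \eqref{eq} with a monotone flux are studied in \cite{KKK}.

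For nearest-neighbour jumps the gradient condition was removed in \cite{Var,FUY,VY}; see \cite{FGW} for a quantitative theory. The limit is then a local quasilinear equation. It contracts the $L^1$ distance whenever its diffusion matrix is Lipschitz, so discontinuities of the initial profile do no harm.

Randomness that survives a zero-noise limit is known for ordinary differential equations \cite{BB} and for curvature flow \cite{DLN}, and is expected in turbulence \cite{BMEG}. Scale-invariant data as a source of non-uniqueness are central to \cite{JS,ABC}. These works guided our construction. We know of no earlier example of this kind for a reversible, uniformly elliptic lattice gas with Bernoulli equilibria.

\subsection{Our contributions}

We prove three results.
\begin{enumerate}
\item For all $d\ge1$ and $\gamma\in(0,2)$, and from every initial configuration, the density is close to a weak solution of \eqref{eq} outside an event of probability $e^{-cn^d}$ (Theorem \ref{thm:conc}). No entropy bound is assumed.
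\item For uniformly continuous profiles that are square-integrable perturbations of a constant, the weak solution is unique, so the hydrodynamic limit holds (Theorem \ref{thm:hl}). If the range of the rates may grow slowly with $n$, every positive continuous symmetric $D$ occurs (Corollary \ref{cor:all}).
\item For $d\ge2$, one point of discontinuity can destroy the law of large numbers (Theorem \ref{thm:fail}). The rates do not depend on $n$, and the initial law is the usual product measure. Moreover, fixing the initial configuration in a box whose size does not depend on $n$ selects either of two macroscopically different evolutions, with probability as close to one as we like.
\end{enumerate}

The third result is the main one. Non-uniqueness for \eqref{eq} would not be enough to prove it, since the particle system might always select the same solution. We construct two self-similar solutions, each protected by a trapping region, and we follow the particle system through all the scales between $1$ and $n$.

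Our basic microscopic estimate combines Fritz's localization of the entropy \cite{Fritz} with the exponential estimates of \cite{GPV,KOV}. Products of occupation variables are replaced one factor at a time, as in \cite{GJS}.

\subsection{Remarks and open questions}

Unlike \cite{CGN}, we allow only one particle per site, we assume that the rates are bounded below, and we have no slow barrier. We do not know whether the breakdown occurs for $d=1$. In our example we do not prove that the law of the density converges: we prove that none of its limit points is deterministic. Our lower bound on the probability of each outcome is positive but very small, and it would be interesting to describe the limiting law.

\subsection{Outline of the article}

Section \ref{sec:model} contains the model and the results. Section \ref{sec:heur} explains the mechanisms and states the microscopic estimates. Sections \ref{sec:tight} and \ref{sec:char} prove the positive results, and Section \ref{sec:fail} proves the breakdown. The microscopic estimates are proved in Section \ref{sec:rep}. Appendix \ref{app:weak} treats weak solutions, and Appendix \ref{app:trap} constructs the trapping regions.

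\section{Microscopic models and main results}\label{sec:model}

\subsection{Stochastic setup and infinitesimal generator}

Fix $d\ge1$ and $\gamma\in(0,2)$, and let $K(z)=|z|^{-d-\gamma}$. The state space is $\Omega=\{0,1\}^{\Z^d}$. We write $\tau_x\eta=\eta(x+\cdot)$, $Q_m=\{x\in\Z^d:|x|_\infty\le m\}$, and $\nu_a$ for the Bernoulli product measure of density $a$. For a bond $b=\{x,y\}$ with $x\ne y$, we put $K(b)=K(y-x)$, we let $\eta^b$ be $\eta$ with $\eta(x)$ and $\eta(y)$ exchanged, and we set $\nabla_bf(\eta)=f(\eta^b)-f(\eta)$. The generator acts on local functions by
\[
\mathcal Lf=\sum_bK(b)\,c_b\,\nabla_bf .
\]

\begin{hyp}\label{hyp}
There are $\Lambda\ge1$ and $R\in\mathbb N$ such that, for every $b=\{x,y\}$:
\begin{enumerate}
\item $1\le c_b\le\Lambda$ and $c_b(\eta^b)=c_b(\eta)$;
\item $c_b$ depends only on the sites of $(x+Q_R)\cup(y+Q_R)$;
\item if $|x-y|_\infty>2R$, then $c_b(\eta)=\mathsf c(\tau_x\eta,\tau_y\eta)$, where $\mathsf c(\xi,\zeta)=\mathsf c(\zeta,\xi)$ is a fixed function of the restrictions of $\xi$ and $\zeta$ to $Q_R\setminus\{0\}$.
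\end{enumerate}
\end{hyp}

The process $(\eta_t)$ exists by \cite[Theorem I.3.9]{Lig}, and every $\nu_a$ is reversible. We write $\PP_\eta$ or $\PP_\mu$ for its law. Its \emph{conductivity} is the polynomial
\[
D(a,a')=\int\mathsf c\;d(\nu_a\otimes\nu_{a'}).
\]
For instance, $\mathsf c(\xi,\zeta)=1+\xi(e_1)\zeta(e_1)$ gives $D(a,a')=1+aa'$, which does not come from any function $F$.

\subsection{Hydrodynamic equations}

Let $\cM$ be the set of measurable functions $\R^d\to[0,1]$, with the weak-$*$ topology of $L^\infty$. It is compact and metrizable. We write $\la f,G\ra=\int fG$. Inside an integral over $(u,v)$ we abbreviate $K=K(v-u)$ and $[f]=f(v)-f(u)$. Let $\fD_\Lambda$ be the set of continuous symmetric functions $D:[0,1]^2\to[1,\Lambda]$, and put
\[
\Phi(a,a')=(a'-a)D(a,a').
\]

\begin{definition}\label{def:weak}
Let $D\in\fD_\Lambda$. A continuous path $\rho:[0,\infty)\to\cM$ is a \emph{weak solution} of \eqref{eq} if:
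\begin{enumerate}
\item $\int_0^T\iint_{B\times B}K[\rho_t]^2\,du\,dv\,dt<\infty$ for every ball $B$ and every $T$;
\item for every $G\in C_c^\infty(\R^d)$ and $t\ge0$,
\[
\la\rho_t-\rho_0,G\ra=-\frac12\int_0^t\iint K\,\Phi\big(\rho_s(u),\rho_s(v)\big)\,[G]\,du\,dv\,ds .
\]
\end{enumerate}
We denote by $\cW(D)$ the set of all weak solutions, and by $\cW(D,g)$ the set of those with $\rho_0=g$.
\end{definition}

The set $\cW(D)$ is invariant under translations and under the scalings $\rho_t(u)\mapsto\rho_{\lambda^\gamma t}(\lambda u)$. Concatenating two weak solutions in time gives a weak solution.

\subsection{Empirical densities}

For every \emph{real} $n\ge1$ let
\[
\eta^n_t=\eta_{n^\gamma t},\qquad \pi^n_t(u)=\eta^n_t(\lfloor nu\rfloor),
\]
with integer parts taken coordinatewise. Thus $\pi_t^n\in\cM$, and $\pi^{\lambda n}_t(u)=\pi^n_{\lambda^\gamma t}(\lambda u)$. Fix a sequence $(G_i)$ in $C_c^\infty(\R^d)$ such that every $G\in C_c^\infty$ is the $C^1$ limit of a subsequence with supports in a common ball. For paths in $\cM$ put
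\[
\dist(\pi,\pi')=\sum_{i\ge1}2^{-i}\min\Big\{1,\ \sup_{t\le i}|\la\pi_t-\pi'_t,G_i\ra|\Big\}.
\]
This metrizes weak-$*$ convergence, uniformly on bounded time intervals. Initial laws $(\mu_n)$ are \emph{associated} to $g\in\cM$ if $\pi_0^n\to g$ in $\mu_n$-probability.

\subsection{The main theorems}

\begin{thm}\label{thm:conc}
Assume Hypothesis \ref{hyp}. For every $\alpha>0$ there are $c>0$ and $n_0$ such that
\[
\sup_{\eta\in\Omega}\PP_\eta\big(\dist(\pi^n,\cW(D))\ge\alpha\big)\le e^{-cn^d}\qquad\text{for all }n\ge n_0 .
\]
If $(\mu_n)$ is associated to $g$, then $\dist(\pi^n,\cW(D,g))\to0$ in $\PP_{\mu_n}$-probability.
\end{thm}

\begin{thm}[Hydrodynamic limit]\label{thm:hl}
Assume Hypothesis \ref{hyp}. Let $g\in\cM$ satisfy $g-\theta\in L^2(\R^d)$ for some $\theta\in[0,1]$. Suppose that
\begin{enumerate}
\item[(a)] $g$ is uniformly continuous, or
\item[(b)] $\Phi(a,a')$ is nondecreasing in $a'$.
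\end{enumerate}
Then \eqref{eq} has exactly one weak solution $\rho$ with $\rho_0=g$, and $\dist(\pi^n,\rho)\to0$ in $\PP_{\mu_n}$-probability for every sequence $(\mu_n)$ associated to $g$.
\end{thm}

Given $D\in\fD_\Lambda$ and $R\in\mathbb N$, let $\bar\eta_R(x)$ be the average of $\eta$ over $x+(Q_R\setminus\{0\})$, and define
\begin{equation}\label{bern}
c_{\{x,y\}}(\eta)=D\big(\bar\eta_R(x),\bar\eta_R(y)\big)\ \text{ if }|x-y|_\infty>2R,\qquad c_{\{x,y\}}=1\ \text{ otherwise}.
\end{equation}
These rates satisfy Hypothesis \ref{hyp}. Their conductivity $D_R$ is a Bernstein polynomial of $D$, so $D_R\to D$ uniformly as $R\to\infty$.

\begin{cor}\label{cor:all}
For every $D\in\fD_\Lambda$ there is a sequence $R_n\to\infty$ such that, with the rates \eqref{bern} and $R=R_n$, we have $\dist(\pi^n,\cW(D,g))\to0$ in probability whenever $(\mu_n)$ is associated to $g$. If $D$ is $C^1$, the conclusion of Theorem \ref{thm:hl} holds for these models under the same assumptions on $g$ and $\Phi$.
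\end{cor}

\begin{thm}[Breakdown of the law of large numbers]\label{thm:fail}
Let $d\ge2$, $\gamma\in(0,2)$ and $\Lambda>1$. There are rates satisfying Hypothesis \ref{hyp} with this $\Lambda$, and a function $g_*:\R^d\to[\frac14,\frac34]$, homogeneous of degree zero and smooth away from the origin, with the following property.

Let $g:\R^d\to[0,1]$ agree with $g_*$ near the origin, and let $\mu_n$ be the product measure with $\mu_n(\eta(x)=1)=g(x/n)$. Then there are $t_*>0$, $G\in C_c^\infty(\R^d)$ and $a_-<a_+$ such that the events
\[
\mathcal B^+_n=\{\la\pi^n_{t_*},G\ra\ge a_+\},\qquad\mathcal B_n^-=\{\la\pi^n_{t_*},G\ra\le a_-\}
\]
satisfy:
\begin{enumerate}
\item $\liminf_n\PP_{\mu_n}(\mathcal B_n^\pm)>0$. In particular, no subsequence of $(\pi^n)$ has a deterministic limit.
\item For every $\beta>0$ there is a finite set $Q\subset\Z^d$ such that, for all large $n$, there are $\xi_n^\pm\in\{0,1\}^Q$ with
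\[
\PP_{\mu_n}\big(\mathcal B_n^\pm\ \big|\ \eta_0=\xi_n^\pm\text{ on }Q\big)\ge1-\beta .
\]
\end{enumerate}
\end{thm}

We may take $g-\frac12$ compactly supported and smooth away from the origin. So assumption (a) of Theorem \ref{thm:hl} cannot be relaxed at even one point. For such a profile, Theorems \ref{thm:conc} and \ref{thm:fail} also show that \eqref{eq}, with a polynomial $D$, has more than one weak solution.

\subsubsection{Strategy of the proof}
Theorem \ref{thm:conc} follows from one deviation estimate, Proposition \ref{prop:key}. Theorem \ref{thm:hl} then reduces to uniqueness, which holds because $\Phi$ is always monotone near the diagonal. For Theorem \ref{thm:fail} we find two sets of solutions, each mapped strictly into itself by a dilation. The bound of Theorem \ref{thm:conc} is summable along a geometric sequence of scales. Hence a system that is near one of the two sets at a large microscopic scale stays near it at all larger scales.

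\section{Heuristic derivation}\label{sec:heur}

\subsection{The equation}

For $G\in C_c^\infty(\R^d)$ let $G^n(x)$ be the average of $G$ over the cell $(x+[0,1)^d)/n$. By Dynkin's formula,
\[
M^n_t(G)=\la\pi^n_t-\pi^n_0,G\ra-\int_0^t\cA^n_G(\eta^n_s)\,ds
\]
is a martingale, where
\[
\cA_G^n(\eta)=-n^{\gamma-d}\sum_{b=\{x,y\}}K(b)\,c_b(\eta)\,\big(\eta(y)-\eta(x)\big)\big(G^n(y)-G^n(x)\big).
\]
We have $n^\gamma\sum_bK(b)(G^n(y)-G^n(x))^2\le Cn^d$. Therefore $\exp\{\lambda n^dM_t^n(G)-C\lambda^2n^dt\}$ is a supermartingale for $|\lambda|\le1$. It follows that, for all $T,\beta>0$, there is $c>0$ with
\begin{equation}\label{mart}
\sup_\eta\PP_\eta\Big(\sup_{t\le T}|M^n_t(G)|>\beta\Big)\le2e^{-cn^d}.
\end{equation}

Since $\gamma<2$, the short jumps should establish local equilibrium without transporting any macroscopic mass. The two ends of a long jump then see independent Bernoulli environments, which suggests \eqref{eq}. This is why no gradient condition is needed. The next two statements, proved in Section \ref{sec:rep}, make the argument precise.

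\begin{prop}\label{prop:key}
For all $L,T\ge1$ there is $C$ such that the following holds for every $n\ge1$. Give each bond $b=\{x,y\}\subset Q_{Ln}$ an orientation. Let $\psi_b:[0,T]\times\{0,1\}^{Q_{Ln}}\to\R$ be bounded and measurable, with $\psi_b(t,\xi^b)=\psi_b(t,\xi)$. Put
\begin{align*}
X(\psi)&=n^{\gamma-d}\int_0^T\sum_bK(b)\,\psi_b(t,\eta^n_t)\big(\eta^n_t(y)-\eta^n_t(x)\big)\,dt,\\
\|\psi\|^2&=n^{\gamma-d}\int_0^T\sum_bK(b)\,\|\psi_b(t,\cdot)\|_\infty^2\,dt .
\end{align*}
Then $\sup_\eta\PP_\eta\big(|X(\psi)|>C\|\psi\|\big)\le2e^{-n^d}$.
\end{prop}

For $\rho\in\cM$ and $\eps,\iota\in(0,1)$, let $\rho^\iota(u)$ be the average of $\rho$ over $u+[0,\iota)^d$, and put
\[
\cA_G^{\eps,\iota}(\rho)=-\frac12\iint_{\eps<|u-v|\le1/\eps}K\,\Phi\big(\rho^\iota(u),\rho^\iota(v)\big)[G]\,du\,dv .
\]
This is a bounded continuous function on $\cM$.

\begin{lem}[Replacement Lemma]\label{lem:rep}
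Fix $G$ and $T$. There are constants $C$ and $C_\eps$ such that, for all $\eps,\iota\in(0,1)$ and all large $n$, the bound
\[
\sup_{t\le T}\Big|\int_0^t\big\{\cA^n_G(\eta^n_s)-\cA_G^{\eps,\iota}(\pi^n_s)\big\}ds\Big|\le C(\eps^{1-\gamma/2}+\eps^\gamma)+C_\eps\,\iota^{\gamma/2}
\]
fails with $\PP_\eta$-probability at most $e^{-n^d/2}$, uniformly in $\eta$.
\end{lem}

\subsection{The source of randomness}

This subsection is only motivation. In the plane, take $g_*=\frac12+\frac14\cos k\vartheta$ in polar coordinates, with $k$ large. Under the linear equation $D\equiv1$, the oscillations cancel near the origin and leave an expanding flat core of density almost $\frac12$.

Now increase $D(a,a')$ slightly when one density lies in a narrow band just above $\frac12$ and the other is well above $\frac12$. A core below the band feels nothing, and stays there. A core inside the band draws extra mass from the dense sectors, and this supply keeps it inside the band while it expands. Both states are self-sustaining. At time zero the core is a single point, so the profile does not say which state it is in. The particles near the origin do.

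\section{Tightness and energy estimates}\label{sec:tight}

We prove the first assertion of Theorem \ref{thm:conc} by contradiction. Suppose that there are $\alpha>0$, $n_j\to\infty$ and $\eta^j\in\Omega$ with
\begin{equation}\label{contra}
\PP_{\eta^j}\big(\dist(\pi^{n_j},\cW(D))\ge\alpha\big)\ge e^{-n_j^d/j}.
\end{equation}
For each integer $T$ and each ball $B$ centred at the origin with integer radius, fix a countable family of antisymmetric continuous functions $H(t,u,v)$, compactly supported in $[0,T]\times\{(u,v)\in B^2:u\ne v\}$. We choose it dense among the antisymmetric elements of $L^2([0,T]\times B^2,K\,du\,dv\,dt)$. Consider the following countable list of events, in which $T$ is an integer, $\beta,\eps,\iota$ are rational, and $G$ is one of the $G_i$:
\begin{enumerate}
\item[(E1)] $\sup_{t\le T}|M^n_t(G)|\le\beta$;
\item[(E2)] the bound of Lemma \ref{lem:rep};
\item[(E3)] $|X(\psi)|\le C\|\psi\|$ for $\psi_{\{x,y\}}=H(t,x/n,y/n)$, with $H$ in one of the families above.
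\end{enumerate}
Each event fails with probability at most $e^{-cn^d}$ for large $n$, with $c>0$ depending on the event. By \eqref{contra} and a diagonal argument, we can choose \emph{realizations} $\pi^j$ of $\pi^{n_j}$ such that $\dist(\pi^j,\cW(D))\ge\alpha$, and such that each event of the list holds for all large $j$.

By (E1) and (E2),
\[
\limsup_j\sup_{s,t\le T,\ |t-s|\le\tau}|\la\pi^j_t-\pi^j_s,G_i\ra|\le C(\eps^{1-\gamma/2}+\eps^\gamma)+C_\eps(\iota^{\gamma/2}+\tau).
\]
The right side is as small as we like if we choose first $\eps$, and then $\iota$ and $\tau$. By the Arzel\`a--Ascoli argument, a subsequence of $(\pi^j)$ converges to a continuous path $\rho$ in $\cM$. Passing to the limit in (E3) gives
\[
\Big|\int_0^T\iint K\,H\,[\rho_t]\,du\,dv\,dt\Big|\le C\Big(\int_0^T\iint K\,H^2\,du\,dv\,dt\Big)^{1/2},
\]
where $C$ depends only on $B$ and $T$. By the Riesz representation theorem, $\rho$ satisfies condition (1) of Definition \ref{def:weak}.

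\section{Characterization of limit points}\label{sec:char}

By (E1) and (E2), the path $\rho$ satisfies
\[
\Big|\la\rho_t-\rho_0,G_i\ra-\int_0^t\cA^{\eps,\iota}_{G_i}(\rho_s)\,ds\Big|\le C(\eps^{1-\gamma/2}+\eps^\gamma)+C_\eps\iota^{\gamma/2}.
\]
Let $\iota\to0$, using Lebesgue's differentiation theorem. Then let $\eps\to0$, using condition (1) and dominated convergence. We obtain condition (2) for each $G_i$, and hence for all $G$ by density. So $\rho\in\cW(D)$, which contradicts $\dist(\pi^j,\cW(D))\ge\alpha$. This proves the first assertion of Theorem \ref{thm:conc}. The second assertion follows from the next lemma.

\begin{lem}\label{lem:near}
Let $D\in\fD_\Lambda$, $g\in\cM$ and $\alpha>0$. There are $\alpha'>0$ and a neighbourhood $U$ of $g$ in $\cM$ such that every path with $\pi_0\in U$ and $\dist(\pi,\cW(D))<\alpha'$ satisfies $\dist(\pi,\cW(D,g))<\alpha$.
\end{lem}

\begin{proof}
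The set $\cW(D)$ is compact by Lemma \ref{lem:compact}. So if $\pi^j_0\to g$ and $\dist(\pi^j,\cW(D))\to0$, a subsequence of $(\pi^j)$ converges to an element of $\cW(D,g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hl} and Corollary \ref{cor:all}]
By Theorem \ref{thm:conc}, $\cW(D,g)$ is not empty. By Proposition \ref{prop:uniq}, it has at most one element. This proves Theorem \ref{thm:hl}. For the rates \eqref{bern}, Lemma \ref{lem:compact} gives
\begin{equation}\label{usc}
\sup_{\rho\in\cW(D_R)}\dist(\rho,\cW(D))\longrightarrow0\qquad\text{as }R\to\infty .
\end{equation}
By Theorem \ref{thm:conc}, if $R_n\to\infty$ slowly enough, then $\dist(\pi^n,\cW(D))\to0$ in probability, uniformly in the initial configuration. Lemma \ref{lem:near} and Proposition \ref{prop:uniq} complete the proof.
\end{proof}

\section{Breakdown of the law of large numbers}\label{sec:fail}

Define the dilation $(\Sigma\pi)_t(u)=\pi_{2t}(2^{1/\gamma}u)$. It is uniformly continuous for $\dist$, and $\Sigma\pi^\ell=\pi^{2^{1/\gamma}\ell}$. A path is \emph{self-similar} if $\rho_t(u)=\rho_1(t^{-1/\gamma}u)$ for all $t>0$. The following proposition is proved in Appendix \ref{app:trap}.

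\begin{prop}[Two trapping regions]\label{prop:trap}
Let $d\ge2$ and $\Lambda>1$. There are $D_*\in\fD_\Lambda$, a function $g_*$ as in Theorem \ref{thm:fail}, and two compact subsets $\cS_\pm$ of $\cS=\cW(D_*,g_*)$ such that:
\begin{enumerate}
\item $\max_{\cS_-}\la\rho_1,G_*\ra<\min_{\cS_+}\la\rho_1,G_*\ra$ for some $G_*\in C_c^\infty(\R^d)$;
\item $\Sigma\cS_\pm$ is contained in the interior of $\cS_\pm$ relative to $\cS$;
\item there are self-similar solutions $\rho^\pm\in\cS_\pm$ with $\rho^\pm_t\to g_*$ in $L^1_{\rm loc}$ as $t\to0$, and every $\rho\in\cS$ that coincides with $\rho^\pm$ on some interval $[0,\tau]$, $\tau>0$, belongs to $\cS_\pm$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
\textbf{I) Trapping of approximate solutions.} By (2) and compactness, there is $\alpha_0>0$ such that every element of $\cS$ within distance $\alpha_0$ of $\Sigma\cS_\pm$ belongs to $\cS_\pm$. Since $\Sigma$ is uniformly continuous, for all small $\alpha>0$ and every path $\pi$,
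\begin{equation}\label{step}
\dist(\pi,\cS_\pm)<\alpha\ \text{ and }\ \dist(\Sigma\pi,\cS)<\alpha\quad\Longrightarrow\quad\dist(\Sigma\pi,\cS_\pm)<\alpha .
\end{equation}
Indeed, an element of $\cS$ within distance $\alpha$ of $\Sigma\pi$ is then within distance $\alpha_0$ of $\Sigma\cS_\pm$. By (1), we can fix such an $\alpha$, and numbers $a_-<a_+$, so that
\begin{equation}\label{sep}
\dist(\pi,\cS_+)<\alpha\Rightarrow\la\pi_1,G_*\ra\ge a_+,\qquad\dist(\pi,\cS_-)<\alpha\Rightarrow\la\pi_1,G_*\ra\le a_- .
\end{equation}

\textbf{II) Choice of the seeds and of the rates.} Lemma \ref{lem:near} gives $\alpha'>0$ and a neighbourhood $U$ of $g_*$ such that
\begin{equation}\label{U}
\pi_0\in U\ \text{ and }\ \dist(\pi,\cW(D_*))<\alpha'\quad\Longrightarrow\quad\dist(\pi,\cS)<\alpha .
\end{equation}
We may assume that $U=\{\varrho\in\cM:|\la\varrho-g_*,G_i\ra|<3\beta_0\text{ for all }i\le i_0\}$. By (3), for $\tau>0$ small,
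\begin{equation}\label{tau}
\int|\rho^\pm_s-g_*|\,|G_i|\le\beta_0\qquad\text{for all }s\le\tau,\ i\le i_0 .
\end{equation}

Let $\tilde\rho\in\cW(D_*,\rho^\pm_\tau)$. Following $\rho^\pm$ until time $\tau$, and then $\tilde\rho$, we obtain an element of $\cS$. By (3), it belongs to $\cS_\pm$. The path $\tilde\rho$ is the shift in time of this element by $\tau$, and the compact set $\cW(D_*)$ is equicontinuous in time. So we can fix $\tau$ such that \eqref{tau} holds and every such $\tilde\rho$ is within distance $\alpha/2$ of $\cS_\pm$. After decreasing $\alpha'$, Lemma \ref{lem:near} gives neighbourhoods $U_\pm$ of $\rho_\tau^\pm$ such that
\begin{equation}\label{Upm}
\pi_0\in U_\pm\ \text{ and }\ \dist(\pi,\cW(D_*))<\alpha'\quad\Longrightarrow\quad\dist(\pi,\cS_\pm)<\alpha .
\end{equation}
We may assume that $U$ and $U_\pm$ are defined by finitely many smooth test functions, all supported in a ball $B_L$ centred at the origin.

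We take the rates \eqref{bern} built from $D_*$, with $R$ fixed so large that the supremum in \eqref{usc} is below $\alpha'/2$. By Theorem \ref{thm:conc}, for all large $\ell$,
\begin{equation}\label{allscales}
\sup_\eta\PP_\eta\big(\dist(\pi^\ell,\cW(D_*))\ge\alpha'\big)\le e^{-c\ell^d}.
\end{equation}
These choices do not depend on $g$, $\beta$ or $n$.

\textbf{III) Propagation through the scales.} Choose $\kappa>0$ such that $g=g_*$ on $B_{2\kappa L}$, and let $\ell_*$ be a large constant. For large $n$, write $\kappa n=2^{J/\gamma}\ell_0$ with $J\in\mathbb N$ and $\ell_0\in[\ell_*,2^{1/\gamma}\ell_*)$. Put $\ell_j=2^{j/\gamma}\ell_0$.

Let $\mu^\pm$ be the product measure that agrees with $\mu_n$ outside $\{|x|\le2L\ell_0\}$, and whose parameter at a site $x$ of this set is the average of $\rho_\tau^\pm$ over $(x+[0,1)^d)/\ell_0$. On $B_L$, the mean of $\pi_0^{\ell_0}$ is the cell average of $\rho_\tau^\pm$. By Hoeffding's inequality,
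\[
\mu^\pm(\pi_0^{\ell_0}\notin U_\pm)\le Ce^{-c\ell_0^d}.
\]
Let $1\le j\le J$, and consider the mean of $\pi_0^{\ell_j}$ on $B_L$. On the cell of a modified site, it is the cell average of $\rho^\pm_{\tau2^{-j}}$, by self-similarity. On the cell of any other site $x$, it is $g(x/n)=g_*(x/\ell_j)$, by homogeneity. By \eqref{tau}, its integral against $G_i$, $i\le i_0$, is within $2\beta_0$ of $\la g_*,G_i\ra$ when $\ell_*$ is large. Hoeffding's inequality gives
\[
\mu^\pm(\pi_0^{\ell_j}\notin U)\le Ce^{-c\ell_j^d}.
\]
The constants do not depend on $j$, $n$ or $\ell_*$.

Together with \eqref{allscales}, these bounds show that, outside an event of $\PP_{\mu^\pm}$-probability $C\sum_{j\ge0}e^{-c\ell_j^d}$, the hypothesis of \eqref{Upm} holds for $\pi^{\ell_0}$ and the hypothesis of \eqref{U} holds for $\pi^{\ell_1},\dots,\pi^{\ell_J}$. Then \eqref{step} gives $\dist(\pi^{\ell_j},\cS_\pm)<\alpha$ for all $j\le J$, by induction. Given $\beta$, we fix $\ell_*$ so that the exceptional probability is at most $\beta$.

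Set $t_*=\kappa^\gamma$ and $G=\kappa^{-d}G_*(\cdot/\kappa)$. Then $\la\pi_1^{\ell_J},G_*\ra=\la\pi^n_{t_*},G\ra$, so \eqref{sep} gives $\PP_{\mu^\pm}(\mathcal B_n^\pm)\ge1-\beta$.

The measures $\mu^\pm$ and $\mu_n$ differ only on $Q=\{|x|\le2^{1+1/\gamma}L\ell_*\}$, which does not depend on $n$. So $\PP_{\mu^\pm}$ is a mixture of the conditional laws $\PP_{\mu_n}(\,\cdot\mid\eta_0=\xi\text{ on }Q)$, and assertion (2) of the theorem follows. For large $n$, each $\xi\in\{0,1\}^Q$ has $\mu_n$-probability at least $4^{-|Q|}$. Taking $\beta=\frac12$ gives assertion (1).
\end{proof}

\section{Proof of the Replacement Lemma}\label{sec:rep}

\subsection{Proof of Proposition \ref{prop:key}}

Let $\mathcal B$ be any event with $\PP_\eta(\mathcal B)\ge e^{-n^d}$. Put $\nu=\nu_{1/2}$, $\PP'=\PP_\eta(\,\cdot\mid\mathcal B)$ and $\PP^*=\frac12(\PP'+\PP_\nu)$. Let $\mu_t$ be the law of $\eta^n_t$ under $\PP^*$, and let $f^m_t$ be the density of its marginal on $Q_m$ with respect to $\nu$. Then $\frac12\le f_t^m\le2^{|Q_m|}$. Since $\PP'\le e^{n^d}\PP_\eta$, the map $t\mapsto f_t^m$ is Lipschitz. For $b\subset Q_m$ put
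\[
\cD_b^m(t)=\int\big(\nabla_b\sqrt{f^m_t}\big)^2d\nu\le2 .
\]
By convexity, $\cD_b^m$ is nondecreasing in $m$. With $m_0=\lceil Ln\rceil$, we claim that
\begin{equation}\label{dir}
n^{\gamma-d}\int_0^T\sum_{b\subset Q_{m_0}}K(b)\,\cD_b^{m_0}(t)\,dt\le C(L,T).
\end{equation}

The claim implies the proposition. Indeed, the change of variables $\eta\mapsto\eta^b$ and the Cauchy--Schwarz inequality give
\[
\Big|\int\psi_b\,(\eta(y)-\eta(x))\,d\mu_t\Big|=\frac12\Big|\int\psi_b\,(\eta(y)-\eta(x))\,\nabla_bf_t^{m_0}\,d\nu\Big|\le\|\psi_b\|_\infty\sqrt{\cD_b^{m_0}} .
\]
Thus $|\EE^*X(\psi)|\le C'\|\psi\|$. Since $\EE_\nu X(\psi)=0$, we get $|\EE'X(\psi)|\le2C'\|\psi\|$. Therefore neither of the events $\{\pm X(\psi)>2C'\|\psi\|\}$ can serve as $\mathcal B$.

\textbf{I) An exponential martingale.} Put $m_1=2(m_0+R)$, $\Theta(m)=(1-m/m_1)_+^2$ and $\theta_m=\Theta(m)-\Theta(m+1)$, so that $\sum_{m\ge0}\theta_m=1$. The function $V_t=\frac14\sum_m\theta_m\log f_t^m$ is local. The variable
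\[
Z=V_T(\eta^n_T)-V_0(\eta^n_0)-\int_0^T\big(\partial_tV_t+n^\gamma e^{-V_t}\mathcal Le^{V_t}\big)(\eta^n_t)\,dt
\]
satisfies $\EE_\eta e^Z=\EE_\nu e^Z=1$. By Jensen's inequality, $\EE'Z\le n^d$ and $\EE_\nu Z\le0$. Moreover, $\int\partial_tV_t\,d\mu_t=0$ for almost every $t$, $\int V_T\,d\mu_T\ge0$, and $V_0\le|Q_{m_1}|$. Hence
\begin{equation}\label{expm}
-n^\gamma\int_0^T\sum_bK(b)\int c_b\,\big(e^{\nabla_bV_t}-1\big)\,d\mu_t\,dt\le Cn^d .
\end{equation}

\textbf{II) The contribution of one bond.} Fix $t$ and $b=\{x,y\}$. Put
\[
m^-=\min\{|x|_\infty,|y|_\infty\},\quad m^+=\max\{|x|_\infty,|y|_\infty\}+R,\quad\Theta^\pm=\Theta(m^\pm),\quad\vartheta=\Theta^--\Theta^+ .
\]
Only bonds with $m^-<m_1$ contribute to \eqref{expm}, and for them $0<\vartheta\le1$. Let $s_m(\eta)=(f^m(\eta^b)/f^m(\eta))^{1/2}$, which equals $1$ when $m<m^-$. Then $\nabla_bV=\frac12\sum_m\theta_m\log s_m$, and convexity of the exponential gives
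\begin{equation}\label{convex}
e^{\nabla_bV}-1\le\frac12\sum_{m\ge m^+}\theta_m(s_m-1)+\frac12\sum_{m^-\le m<m^+}\frac{\theta_m}{\vartheta}\,(s_m^\vartheta-1).
\end{equation}
For $m\ge m^+$, the rate $c_b$ depends only on sites of $Q_m$. Therefore
\[
\int c_b(s_m-1)\,d\mu=-\frac12\int c_b\big(\nabla_b\sqrt{f^m}\big)^2d\nu\le-\frac12\cD_b^m .
\]
Now let $m^-\le m<m^+$, and write $s=s_m$, $F=f^{m^+}$ and $F^b(\eta)=F(\eta^b)$. Since $s(\eta^b)=1/s(\eta)$,
\[
\int c_b(s^\vartheta-1)\,d\mu=\int_{\{s>1\}}c_b\,(1-s^{-\vartheta})\big\{F(s^\vartheta-1)+F-F^b\big\}d\nu .
\]
For $s>1$ we have $0\le1-s^{-\vartheta}\le s^\vartheta-1\le\vartheta s$. Also $F-F^b\le2\sqrt F\,|\nabla_b\sqrt F|$. Next, $\eta^b$ is either $\eta$ or the configuration $\hat\eta$ obtained by flipping both $x$ and $y$. Since $f^m(\hat\eta)$ depends only on the sites of $Q_m$,
\[
\int Fs^2\,d\nu\le\int\frac{f^m(\eta)+f^m(\hat\eta)}{f^m(\eta)}\,d\mu=2 .
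\]
The Cauchy--Schwarz inequality now gives
\[
\int c_b(s^\vartheta-1)\,d\mu\le C\Big(\vartheta^2+\vartheta\sqrt{\cD_b^{m^+}}\Big).
\]

We insert these bounds in \eqref{convex}, and we use $\sum_{m\ge m^+}\theta_m\cD_b^m\ge\Theta^+\cD_b^{m^+}$. Since $\cD_b^{m^+}\le2$,
\[
-\frac18\Theta^+\cD_b^{m^+}+C\vartheta\sqrt{\cD_b^{m^+}}+C\vartheta^2\le C\min\Big\{\vartheta,\frac{\vartheta^2}{\Theta^+}\Big\}+C\vartheta^2\le\frac{C\vartheta^2}{\Theta^-}\le C\big(\sqrt{\Theta^-}-\sqrt{\Theta^+}\big)^2 .
\]
Consequently
\[
\int c_b\big(e^{\nabla_bV}-1\big)d\mu\le-\frac18\sum_{m\ge m^+}\theta_m\cD_b^m+C\min\Big\{1,\frac{(|x-y|+R)^2}{m_1^2}\Big\}.
\]

\textbf{III) Summation.} Multiply by $K(b)$ and sum over the bonds that meet $Q_{m_1}$. Since $\gamma<2$, the error terms add up to at most $Cn^{d-\gamma}$. For $b\subset Q_{m_0}$ we have
\[
\sum_{m\ge m^+}\theta_m\cD_b^m\ge\Theta(m_0+R)\,\cD_b^{m_0}=\tfrac14\cD_b^{m_0}.
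\]
So \eqref{expm} implies \eqref{dir}. \qed

\subsection{Proof of Lemma \ref{lem:rep}}

The integrand is bounded by $Cn^\gamma+C_\eps$. It is therefore enough to treat a fixed $t$, and then to take a union bound over a grid of mesh $n^{-3}$. We split $\cA_G^n$ according to the length of the bond.

The bonds with $|x-y|>n/\eps$ contribute at most $C\eps^\gamma$. The bonds with $|x-y|\le\eps n$ contribute $X(\psi)$, where
\[
\psi_b(s,\cdot)=-\one_{\{s\le t\}}\,c_b\,\big(G^n(y)-G^n(x)\big)
\]
on these bonds, and $\psi_b=0$ on the others. Here $L$ depends only on $G$ and $R$, and $\|\psi\|^2\le C\eps^{2-\gamma}$. Proposition \ref{prop:key} controls this term.

For the remaining bonds and large $n$, the function $c_b(\eta)(\eta(y)-\eta(x))$ is a fixed linear combination of monomials $\prod_{i=1}^q\eta(z_i)$. The sites $z_i$ are distinct, and $z_i\in x_i+Q_R$ with $x_i\in\{x,y\}$. Let $\bar\eta(x)$ be the average of $\eta$ over the box $x+\{0,\dots,\lfloor\iota n\rfloor-1\}^d$. If each monomial is replaced by $\prod_i\bar\eta(x_i)$, the combination becomes $\Phi(\bar\eta(x),\bar\eta(y))$. The resulting sum is a Riemann sum for $\cA_G^{\eps,\iota}(\pi^n)$, with an error that vanishes uniformly in $\eta$.

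It remains to estimate the cost of this replacement. The difference $\prod_i\eta(z_i)-\prod_i\bar\eta(x_i)$ is the average, over $y_1,\dots,y_q$ in the respective boxes, of
\[
\sum_{i=1}^q\Big(\prod_{j<i}\eta(y_j)\prod_{j>i}\eta(z_j)\Big)\big(\eta(z_i)-\eta(y_i)\big).
\]
We discard the choices in which the $2q$ sites are not distinct; their proportion is $O((\iota n)^{-d})$. In the other choices, the product in parentheses is invariant under the exchange at $b'=\{z_i,y_i\}$. Collecting terms according to $b'$, we write the time integral of the replacement error as $X(\psi)$, with $L$ depending on $G$, $R$ and $\eps$.

Each original bond has weight at most $C_\eps n^{-2d}$. A given $z_i$ comes from at most $C_\eps n^d$ original bonds, and each $y_i$ has weight at most $C(\iota n)^{-d}$. Hence
\[
n^{\gamma-d}K(b')\,\|\psi_{b'}\|_\infty\le C_\eps\,n^{-d}(\iota n)^{-d}.
\]
At most $C_\eps n^d(\iota n)^d$ bonds $b'$ occur, and each has $K(b')\ge c(\iota n)^{-d-\gamma}$. Thus $\|\psi\|^2\le C_\eps\iota^\gamma$, and Proposition \ref{prop:key} completes the proof. \qed

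\appendix

\section{Weak solutions: compactness and uniqueness}\label{app:weak}

Write $\cE(f)=\iint K[f]^2$, $\Gamma(f)(u)=\int K[f]^2dv$ and $\la u\ra=(1+|u|^2)^{1/2}$.

\begin{lem}\label{lem:energy}
Let $D\in\fD_\Lambda$, $\rho\in\cW(D)$ and $\theta\in[0,1]$.
\begin{enumerate}
\item The integral in Definition \ref{def:weak}(1) is at most $C(B,T,\Lambda)$.
\item If $\rho_0-\theta\in L^2$, then $\rho-\theta\in L^\infty(0,T;L^2)\cap L^2(0,T;H^{\gamma/2})$ for all $T$.
\item If $\rho_0\equiv\theta$, then $\rho\equiv\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f=\rho-\theta$, and let $\chi$ be Lipschitz with compact support. Then $\chi f\in L^2(0,T;H^{\gamma/2})$ and $\partial_t(\chi f)\in L^2(0,T;H^{-\gamma/2})$, so we may test the equation with $\chi^2f$. The identity $[f][\chi^2f]=[\chi f]^2-f(u)f(v)[\chi]^2$ gives
\begin{equation}\label{cacc}
\int\chi^2f_t^2+\int_0^t\cE(\chi f_s)\,ds\le\int\chi^2f_0^2+\Lambda\int_0^t\int f_s^2\,\Gamma(\chi)\,du\,ds .
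\end{equation}
Taking $\chi=1$ on $B$ proves (1).

For $L\ge1$, let $\varphi(u)=\la u/L\ra^{-(d+\gamma)/2}$. Then $\Gamma(\varphi)\le C\varphi^2$, uniformly in $L$. For $L=1$ this follows by splitting the integral at $|v-u|=\la u\ra/2$, and the general case follows by scaling. Apply \eqref{cacc} to $\chi=(\varphi-s)_+$, for which $\Gamma(\chi)\le\Gamma(\varphi)$, and let $s\downarrow0$. Gronwall's lemma gives
\[
\int\varphi^2f_t^2+\int_0^t\cE(\varphi f_s)\,ds\le e^{Ct}\int\varphi^2f_0^2 .
\]
This proves (3). Letting $L\to\infty$ proves (2).
\end{proof}

A weak solution solves a linear nonlocal equation whose coefficient $D(\rho_t(u),\rho_t(v))$ is measurable, symmetric and valued in $[1,\Lambda]$. We use the De Giorgi--Nash--Moser estimate for bounded local weak solutions of such equations; see \cite[Theorem 1.2]{FK}, \cite{CCV}, and \cite[Theorem 1.1]{Liao} with $p=2$. It gives $\beta\in(0,1)$ and $C$, depending only on $d,\gamma,\Lambda$, such that every weak solution has a continuous version on $(0,\infty)\times\R^d$ with
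\begin{equation}\label{holder}
|\rho_t(u)-\rho_s(v)|\le C\,t_0^{-\beta/\gamma}\big(|t-s|^{1/\gamma}+|u-v|\big)^\beta\qquad\text{for }s,t\ge t_0>0 .
\end{equation}
We always work with this version.

\begin{lem}\label{lem:compact}
Let $D_j\to D$ uniformly in $\fD_\Lambda$, and let $\rho^j\in\cW(D_j)$. A subsequence of $(\rho^j)$ converges to an element of $\cW(D)$, both for $\dist$ and locally uniformly on $(0,\infty)\times\R^d$.
\end{lem}

\begin{proof}
Lemma \ref{lem:energy}(1) gives $|\la\rho^j_t-\rho^j_s,G\ra|\le C(G,T)|t-s|^{1/2}$ for $s,t\le T$. With \eqref{holder}, this yields a subsequence that converges in both senses. Condition (1) of Definition \ref{def:weak} passes to the limit by Fatou's lemma. In condition (2), the region $|u-v|\le\eps$ contributes at most $C\eps^{1-\gamma/2}$, uniformly in $j$. The rest converges by dominated convergence.
\end{proof}

\begin{prop}\label{prop:uniq}
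Let $D\in\fD_\Lambda$ be $C^1$ and let $g-\theta\in L^2$. Under (a) or (b) of Theorem \ref{thm:hl}, the set $\cW(D,g)$ has at most one element.
\end{prop}

\begin{proof}
Let $\rho,\rho'\in\cW(D,g)$. Put $w=\rho-\rho'$ and $m(u,v)=|[\rho]|+|[\rho']|$. Since $\Phi$ is antisymmetric,
\[
\Phi(\rho(u),\rho(v))-\Phi(\rho'(u),\rho'(v))=B_{uv}\,w(v)-B_{vu}\,w(u),
\]
where $B_{uv}$ is the average of $\partial_2\Phi$ on the segment joining the two pairs. We have $\partial_2\Phi(a,a')=D(a,a')+O(|a'-a|)$, and $D$ is symmetric. Hence $|B_{uv}-B_{vu}|\le Cm$, and there is $m_*>0$ such that $B_{uv},B_{vu}\ge\frac12$ whenever $m\le m_*$.

We use the classical regularization of the $L^1$ norm. For $\kappa>0$, let $\Psi(0)=0$ and $\Psi'(a)=\max\{-1,\min\{1,a/\kappa\}\}$. By Lemma \ref{lem:energy}(2), we may test with $\Psi'(w)$:
\[
\frac d{dt}\int\Psi(w)=-\frac12\iint K\,Z,\qquad Z=\big(B_{uv}w(v)-B_{vu}w(u)\big)\,[\Psi'(w)] .
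\]
We claim that
\begin{equation}\label{kato}
Z\ge-C\kappa m^2\qquad\text{whenever }B_{uv},B_{vu}\ge0 .
\end{equation}
By symmetry, we may assume that $q=[\Psi'(w)]>0$. Then $[w]\ge\kappa q$, and there is $w_*\in[w(u),w(v)]$ with $|w_*|\le\kappa$. Writing
\[
B_{uv}w(v)-B_{vu}w(u)=B_{uv}(w(v)-w_*)+B_{vu}(w_*-w(u))+(B_{uv}-B_{vu})w_*,
\]
we get $Z\ge\kappa\big(\min\{B_{uv},B_{vu}\}\,q^2-Cmq\big)$. If $m\le m_*$, Young's inequality gives \eqref{kato}. If $m>m_*$, it follows from $q\le2$.

In case (b), \eqref{kato} applies to all pairs. In case (a), we first show that
\begin{equation}\label{cont0}
\sup_u|\rho_t(u)-g(u)|\to0\qquad\text{as }t\to0 .
\end{equation}
Take $t_j\to0$ and points $u_j$ such that $g(u_j)$ converges to some $\theta'$. The weak solutions $\rho_{t_jt}(u_j+t_j^{1/\gamma}u)$ have initial data converging to the constant $\theta'$. By Lemmas \ref{lem:compact} and \ref{lem:energy}(3), their values at $(t,u)=(1,0)$ converge to $\theta'$. This proves \eqref{cont0}, and the same holds for $\rho'$.

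By \eqref{cont0} and \eqref{holder}, there is $r_0>0$ such that $m\le m_*$ at all times when $|u-v|\le r_0$. So \eqref{kato} applies to these pairs. For the other pairs, $K$ is integrable and
\[
|Z|\le C\big(|w(u)|+|w(v)|\big)\big(|\Psi'(w(u))|+|\Psi'(w(v))|\big)\le C\big(\Psi(w(u))+\Psi(w(v))\big).
\]
In both cases, with $C$ independent of $\kappa$,
\[
\frac d{dt}\int\Psi(w)\le C\kappa\big(\cE(\rho_t)+\cE(\rho_t')\big)+C\int\Psi(w).
\]
Gronwall's lemma gives $\int\Psi(w_t)\le C(T)\kappa$ for $t\le T$. Letting $\kappa\to0$, we obtain $w=0$.
\end{proof}

\section{Construction of the trapping regions}\label{app:trap}

We prove Proposition \ref{prop:trap}. Here $d\ge2$, so $d>\gamma$. We will choose constants $A$ and $M$ depending only on $d$ and $\gamma$, then a large integer $k$, and finally a small $\delta>0$. The constants $c_1,C_1,C_2$ depend only on $d$ and $\gamma$. Unnumbered constants and $o(\cdot)$ terms may depend on $k$.

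\subsection{The initial profile}

Let $P_t$ be the semigroup of \eqref{eq} for $D\equiv1$. It is convolution with a smooth, positive, isotropic $\gamma$-stable density. Bounded distributional solutions of this linear equation, with or without a source, are given by Duhamel's formula, as one sees by testing with $P_{t-s}G$.

Let $\varsigma$ be the uniform probability on the unit sphere. For each $k\ge1$ there is a homogeneous harmonic polynomial $Y$ of degree $k$ such that
\begin{equation}\label{Y}
\max_{|\omega|=1}Y(\omega)=\max_{|\omega|=1}|Y(\omega)|=1,\qquad\int|Y|^{-1/2}d\varsigma\le C(d)\,k^{d}.
\end{equation}
To see this, let $Y_1,\dots,Y_N$ be an orthonormal basis of the spherical harmonics of degree $k$. Then $\sum_iY_i^2=N\le C(d)k^{d}$ on the sphere. Let $Z=N^{-1/2}\sum_i\xi_iY_i$, with independent standard Gaussian $\xi_i$. Each $Z(\omega)$ is standard Gaussian, and $\max|Z|\le|\xi|$. By Markov's inequality, some realization has $\int|Z|^{-1/2}d\varsigma\le C$ and $\max|Z|\le3\sqrt N$. Take $Y=\pm Z/\max|Z|$. In the plane, $Y=\cos k\vartheta$ on the circle would also do.

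By polar coordinates and Jensen's inequality, for $k\ge2d$,
\begin{equation}\label{vol}
\varkappa_k:=\frac{|\{u:|Y(u)|\le1\}|}{|B_1|}=\int|Y|^{-d/k}d\varsigma\le\big(C(d)k^d\big)^{2d/k}.
\end{equation}
Since also $\varkappa_k\ge1$, we have $\varkappa_k\to1$. Define
\[
h_0(u)=\frac{Y(u)}{4|u|^k}\quad(h_0(0)=0),\qquad g_*=\tfrac12+h_0,\qquad h_t=P_th_0 .
\]
The path $h$ is self-similar. Bochner's relation \cite[Chapter IV, Theorem 3.10]{SW} says that a radial Fourier multiplier acts on $Y\varphi$, with $\varphi$ radial, by acting on $\varphi$ in dimension $d+2k$. Hence
\[
h_1(\varrho\omega)=f(\varrho)\,Y(\omega)\qquad(\varrho\ge0,\ |\omega|=1),
\]
where $f(\varrho)/\varrho^k$ is the convolution of $\frac14|\cdot|^{-k}$ with a stable density in $\R^{d+2k}$. This quotient is continuous and positive on $[0,\infty)$. We call $a_0$ its value at $0$. By self-similarity, $f(\varrho)\to\frac14$ as $\varrho\to\infty$. So $h_1$ extends continuously to the radial compactification of $\R^d$, and therefore
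\begin{equation}\label{far}
|h_1(u)-h_1(v)|\ge\tfrac1{32}\quad\Longrightarrow\quad|u-v|\ge c\,(\la u\ra+\la v\ra).
\end{equation}

\subsection{The conductivity}

Let $\phi(a)=\min\{1,16(a-\frac18)_+\}$. For $M\ge4$ and $0<\delta\le1/(32M)$, let $\sigma:\R\to[0,1]$ be continuous, equal to $0$ outside $(\delta,M\delta)$, and equal to $1$ on $[2\delta,(M-1)\delta]$. For $\eps>0$ define
\[
D_*(\tfrac12+a,\tfrac12+a')=1+\eps\,\frac{\sigma(a)\phi(a')+\phi(a)\sigma(a')}{|a'-a|}.
\]
The numerator vanishes unless $|a'-a|\ge\frac3{32}$. So $D_*$ is continuous and symmetric, and $1\le D_*\le1+11\eps$. Its flux is
\[
\Phi_*(\tfrac12+a,\tfrac12+a')=a'-a+\eps\{\sigma(a)\phi(a')-\phi(a)\sigma(a')\}.
\]
We write densities as $\rho=\frac12+h+w$. For a function $w$ on $(0,\infty)\times\R^d$, put
\begin{gather*}
J_s(u)=\int K\,\phi((h_s+w_s)(v))\,dv,\qquad F^+_s=\eps\,\sigma(h_s+w_s)\,J_s,\\
F_s^-(u)=\eps\,\phi((h_s+w_s)(u))\int K\,\sigma((h_s+w_s)(v))\,dv,\qquad(\cT w)_t=\int_0^tP_{t-s}(F_s^+-F_s^-)\,ds .
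\end{gather*}
The map $\cT$ commutes with the scalings. We also set $J_0=\int K(v)\phi(h_1(v))\,dv$. It is finite because $h_1(0)=0$, and positive because $\sup h_1\ge\frac14$. For small $\lambda>0$ let
\[
r_\lambda=(\lambda/a_0)^{1/k},\qquad E_\lambda=\{u:|u|\le\lambda^{1/(2k)},\ |h_1(u)|\le\lambda\}.
\]
On $E_\lambda$ we have $h_1=(1+o(1))a_0Y$ as $\lambda\to0$. Therefore
\begin{equation}\label{Evol}
|E_\lambda|\le(1+o(1))\,\varkappa_k|B_1|\,r_\lambda^d .
\end{equation}

The next lemma says that only the recent history of the core matters.

\begin{lem}\label{lem:resp}
Let $k>16d$, and let $w$ be measurable with $\sup|w|+M\delta\le\lambda\le\frac1{32}$. As $\lambda\to0$, uniformly in $u,w,\delta,\eps$,
\begin{equation}\label{resp}
(\cT w)_1(u)=\int_{1/2}^1P_{1-s}\big(F_s^+\one_{s^{1/\gamma}E_\lambda}\big)(u)\,ds+o(\eps r_\lambda^\gamma).
\end{equation}
For small $\lambda$ and $s\in[\frac12,1]$, we have $J_0/2\le J_s\le4J_0$ on $s^{1/\gamma}E_\lambda$. Moreover, with $p=4d/\gamma$,
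\begin{equation}\label{Fbound}
\|F_s^\pm\|_p\le C\eps s^{-3/4},\qquad\|F_s^\pm\|_\infty\le C\eps s^{-1}.
\end{equation}
\end{lem}

\begin{proof}
We estimate $F_1^\pm$. The corresponding bounds at other times follow by scaling. If $\sigma((h_1+w_1)(u))>0$ and $\phi((h_1+w_1)(v))>0$, then
\[
|h_1(u)|\le\lambda,\qquad h_1(v)\ge\tfrac3{32}.
\]
So \eqref{far} applies to $u$ and $v$. With $E=\{|h_1|\le\lambda\}$, we obtain
\begin{equation}\label{Fpm}
F_1^+(u)\le C\eps\,\la u\ra^{-\gamma}\one_E(u),\qquad F_1^-(u)\le C\eps\,\la u\ra^{-\gamma/2}\int_E\la v\ra^{-d-\gamma/2}dv .
\end{equation}
Since $\gamma p/2=2d$, this gives \eqref{Fbound}.

On $E\setminus E_\lambda$ we have $f(|u|)\ge c\lambda^{1/2}$, and hence $|Y(u/|u|)|\le C\lambda^{1/2}$. By \eqref{Y}, the set $E\setminus E_\lambda$ lies in a cone of angular measure at most $C\lambda^{1/4}$. Thus \eqref{Fpm} and \eqref{Evol} give
\[
\|F_1^+\one_{E_\lambda^c}\|_p\le C\eps\lambda^{\gamma/(16d)},\qquad\|F_1^-\|_p\le C\eps\,(r_\lambda^d+\lambda^{1/4}).
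\]
Both bounds are $o(\eps r_\lambda^\gamma)$, because $k>16d$ and $d>\gamma$. At time $s$ they are multiplied by $s^{-3/4}$. Since $\|P_{1-s}\|_{L^p\to L^\infty}\le C(1-s)^{-1/4}$, these two parts contribute $o(\eps r_\lambda^\gamma)$ to $(\cT w)_1$.

The part of $F_s^+$ on $s^{1/\gamma}E_\lambda$ with $s\le\frac12$ contributes at most
\[
C\eps\int_0^{1/2}s^{-1+d/\gamma}|E_\lambda|\,ds\le C\eps r_\lambda^d=o(\eps r_\lambda^\gamma).
\]
This proves \eqref{resp}. Finally, $\phi$ is Lipschitz, and $\phi(h_1+w_1)$ vanishes on a fixed neighbourhood of the origin. So $sJ_s\to J_0$ uniformly on $s^{1/\gamma}E_\lambda$ as $\lambda\to0$.
\end{proof}

\subsection{Choice of the constants}

We use two bounds on the semigroup. First, $P_t\one_S\le\min\{1,Ct^{-d/\gamma}|S|\}$, and $d>\gamma$. Hence, for any measurable family of sets with $|S_s|\le\mu$,
\begin{equation}\label{upper}
\int_{1/2}^1P_{1-s}\one_{S_s}\,ds\le C_1\mu^{\gamma/d}.
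\end{equation}
Second, by scaling and positivity of the kernel, if $r^\gamma\le\frac12$, then
\begin{equation}\label{lower}
\int_{1/2}^1P_{1-s}\one_{s^{1/\gamma}B_r}\,ds\ge c_1r^\gamma\qquad\text{on }\overline B_r .
\end{equation}
Put
\[
C_2=4C_1(2|B_1|)^{\gamma/d}+1,\qquad A=10/c_1,\qquad M=2C_2A+4 .
\]
By \eqref{vol}, we can fix $k>16d$ so large that
\begin{equation}\label{k}
\varkappa_k\le\tfrac32,\qquad(8M)^{\gamma/k}\le2,\qquad4C_1A\Big(|B_1|\big(\varkappa_k(8M)^{d/k}-1\big)\Big)^{\gamma/d}<\tfrac14 .
\end{equation}
Given $\delta$, define $r$ and $\eps$ by
\[
a_0r^k=\delta/4,\qquad\eps J_0r^\gamma=A\delta .
\]
Then $r\to0$ and $\eps\to0$ as $\delta\to0$. For small $\delta$ we have $D_*\in\fD_\Lambda$, $|h_1|\le\delta/2$ on $\overline B_r$, and $\overline B_r\subset E_{2M\delta}$. By \eqref{resp}, \eqref{Evol} and \eqref{upper}, for small $\lambda$ and every $w$ as in Lemma \ref{lem:resp},
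\begin{equation}\label{Tbound}
\sup|\cT w|\le C_2\,\eps J_0r_\lambda^\gamma=C_2A\,\delta\,(4\lambda/\delta)^{\gamma/k}.
\end{equation}

\begin{lem}\label{lem:bistable}
Let $\delta$ be small and $\sup|w|\le(M-2)\delta$. Then $\sup|\cT w|\le(M-2)\delta$. Moreover, for every $t>0$:
\begin{enumerate}
\item[$(+)$] if $w_s\ge3\delta$ on $s^{1/\gamma}\overline B_r$ for all $s\in[\frac t2,t]$, then $(\cT w)_t\ge4\delta$ on $t^{1/\gamma}\overline B_r$;
\item[$(-)$] if $w_s\le\delta/2$ on $s^{1/\gamma}\overline B_r$ for all $s\in[\frac t2,t]$, then $(\cT w)_t\le\delta/4$ everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
By scaling, assume $t=1$. Take $\lambda=2M\delta$, so that $r_\lambda^k=8Mr^k$ and the error in \eqref{resp} is $o(\delta)$. The first assertion follows from \eqref{Tbound} and \eqref{k}.

In case $(+)$, we have $2\delta\le h_s+w_s\le(M-1)\delta$ on $s^{1/\gamma}B_r$. So $\sigma=1$ there. By \eqref{resp} and \eqref{lower}, on $\overline B_r$,
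\[
(\cT w)_1\ge\tfrac12c_1\eps J_0r^\gamma-o(\delta)=5\delta-o(\delta).
\]
In case $(-)$, we have $h_s+w_s\le\delta$ on $s^{1/\gamma}B_r$. So $\sigma=0$ there, and the source in \eqref{resp} is supported in $s^{1/\gamma}(E_\lambda\setminus B_r)$. By \eqref{Evol}, this set has measure at most
\[
|B_1|r^d\big(\varkappa_k(8M)^{d/k}-1+o(1)\big).
\]
The source is at most $4\eps J_0$. The conclusion follows from \eqref{upper} and the last condition in \eqref{k}.
\end{proof}

\begin{lem}\label{lem:apriori}
For small $\delta$, every $\rho\in\cS=\cW(D_*,g_*)$ has the form $\frac12+h+w$ with $w=\cT w$ and $\sup|w|\le(M-2)\delta$.
\end{lem}

\begin{proof}
We first show that $\sup|w|\to0$ as $\delta\to0$, uniformly over $\cS$. If not, by scaling there are $\delta_j\to0$, corresponding solutions $\rho^j$, and points $u_j$ such that $|w^j_1(u_j)|$ stays bounded away from zero. Translate both $\rho^j$ and $\frac12+h$ by $u_j$. The two translates have the same initial datum, and their conductivities converge uniformly to $1$. By Lemma \ref{lem:compact}, along a subsequence they converge locally uniformly to two bounded solutions of the linear equation with the same initial datum. These solutions coincide, a contradiction.

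So Lemma \ref{lem:resp} applies with $\lambda=\sup|w|+M\delta$, and $\lambda\to0$ as $\delta\to0$. The function $h+w$ solves the linear equation with the source $F^+-F^-$, which satisfies \eqref{Fbound}. Duhamel's formula gives $w=\cT w$. By \eqref{Tbound}, the number $x=\sup|w|/\delta$ satisfies
\[
x\le C_2A\,\big(4(x+M)\big)^{\gamma/k}.
\]
The right side divided by $x$ is decreasing in $x$. At $x=M-2$ it is at most $2C_2A/(M-2)<1$, by \eqref{k}. Hence $x\le M-2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:trap}}

Fix $\delta$ small. For $\rho=\frac12+h+w\in\cS$, let $\underline m(t)$ and $\overline m(t)$ be the minimum and the maximum of $w_t$ on $t^{1/\gamma}\overline B_r$. Both are continuous on $(0,\infty)$. Lemmas \ref{lem:bistable} and \ref{lem:apriori} give, for every $\tau>0$,
\begin{equation}\label{persist}
\begin{aligned}
\underline m\ge3\delta\text{ on }[\tfrac\tau2,\tau]&\quad\Longrightarrow\quad\underline m\ge4\delta\text{ on }[\tau,\infty),\\
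\overline m\le\delta/2\text{ on }[\tfrac\tau2,\tau]&\quad\Longrightarrow\quad\overline m\le\delta/4\text{ on }[\tau,\infty).
\end{aligned}
\end{equation}
Indeed, as long as the weaker inequality has held since time $\tau/2$, the stronger one holds. By continuity, the weaker one can then never fail. Define
\[
\cS_+=\{\rho\in\cS:\underline m\ge3\delta\text{ on }[\tfrac12,1]\},\qquad\cS_-=\{\rho\in\cS:\overline m\le\delta/2\text{ on }[\tfrac12,1]\}.
\]
By Lemma \ref{lem:compact}, $\cS$ is compact, and convergence in $\cS$ implies locally uniform convergence for $t>0$. So the sets $\cS_\pm$ are compact. Property (1) holds for any smooth probability density $G_*$ supported in $B_r$. Property (2) follows from \eqref{persist} with $\tau=1$, since $\Sigma\cS\subset\cS$.

It remains to construct $\rho^\pm$. Let $\mathcal K_+$ be the set of $w_1\in C(\R^d)$ with $|w_1|\le(M-2)\delta$ on $\R^d$ and $w_1\ge3\delta$ on $\overline B_r$. Define $\mathcal K_-$ in the same way, with the condition $w_1\le\delta/2$ on $\overline B_r$. These sets are nonempty, convex, and closed for locally uniform convergence.

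Extend $w_1$ to a self-similar $w$, and consider the map $w_1\mapsto(\cT w)_1$. By Lemma \ref{lem:bistable}, it sends $\mathcal K_\pm$ into itself. It is continuous, by \eqref{far}, \eqref{Fpm} and dominated convergence. Fix $\beta$ with $\gamma/2<\beta<\min\{1,\gamma\}$. We have $\|P_t\|_{L^\infty\to C^\beta}\le Ct^{-\beta/\gamma}$ for $t\le1$, and $\|P_t\|_{L^p\to C^\beta}\le C$ for $\frac12\le t\le1$. By \eqref{Fbound}, the image of the map is bounded in $C^\beta$, and so it is relatively compact. The Schauder--Tychonoff theorem gives fixed points $w^\pm_1\in\mathcal K_\pm$.

Put $\rho^\pm=\frac12+h+w^\pm$. These paths are self-similar and take values in $[0,1]$. By \eqref{Fbound}, $\|w_t^\pm\|_p\le Ct^{1/4}$, so $\rho_t^\pm\to g_*$ in $L^1_{\rm loc}$. Since $w^\pm=\cT w^\pm$ and $\beta>\gamma/2$, they satisfy Definition \ref{def:weak} on every time interval $[s,T]$ with $s>0$. The bound of Lemma \ref{lem:energy}(1) on $[s,T]$ does not depend on $s$, so we may let $s\to0$. Thus $\rho^\pm\in\cS_\pm$.

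Finally, suppose that $\rho\in\cS$ coincides with $\rho^\pm$ on $[0,\tau]$, where we may assume $\tau\le\frac12$. Then \eqref{persist} shows that $\rho\in\cS_\pm$. This proves (3). \qed

\end{document}
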